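\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mc}[theorem]{Main Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{context}[theorem]{Context}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{discussion}[theorem]{Discussion}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\newcommand{\gC}{\mathfrak C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sol}{Sol}

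\begin{document}

\title{Simple 2-dependent theories are binary over models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Model theory, classification theory, 2-dependent theories, simple theories, amalgamation, definable groups}

\begin{abstract}
A simple theory is 2-dependent iff it has 3-uniqueness over models, iff two types over a model have only boundedly many independent amalgams. No higher amalgamation is assumed; 4-amalgamation over models is a consequence. In such a theory every type of SU-rank 1 is stable or one-based, and connected components of groups obey an exact modular law. If the theory is supersimple, its infinite fields are algebraically closed. If it is also $\aleph_0$-categorical, it has finite rank and is one-based, which extends the theorem of Cherlin, Harrington and Lachlan. For every $n$, a simple theory is $n$-dependent iff it lacks the functional order property $\mathrm{FOP}_n$.
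\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $T$ be a complete first order theory with monster model $\gC$. If $T$ is stable, the type of an independent family over a model is determined by the types of its members. This fails for a vector space over a finite field with a non-degenerate bilinear form. There the type is determined by the types of the \emph{pairs}. Which theories behave like this?

Shelah \cite{Sh863,Sh886} proposed the 2-dependent theories as the counterpart of the stable ones in which bilinear maps are allowed. As evidence he proved a modular law for the minimal type-definable subgroups of bounded index, and he noted that this falls short of showing that 2-dependence is a dividing line. Chernikov and Hempel \cite{CH2,CH3} extended that law. They suggested that $n$-dependence should force linearity over the dependent part of a theory, and conjectured that $n$-dependent fields are dependent.

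We show that among simple theories 2-dependence is a dividing line, that it is exactly the behaviour described above, and that it does force linearity over the stable part.

\begin{definition}\label{0.1}
1) $T$ is \emph{$n$-independent} when for some $\psi(x_1,\dots,x_n;y)$ and tuples $a^\ell_i$ the formulas $\psi(a^1_{i_1},\dots,a^n_{i_n};y)$, for $i_1,\dots,i_n<\omega$, are independent, i.e.\ all their finite Boolean patterns are consistent. Otherwise $T$ is \emph{$n$-dependent}.

\noindent 2) For simple $T$, a \emph{free amalgam} of $p,q\in S(D)$ is a type $\tp(ab/D)$ with $a\models p$, $b\models q$ and $a\ind_D b$.

\noindent 3) Let $M$ be a model. A \emph{vertex} over $M$ is an enumeration of a boundedly closed set containing $M$. An \emph{edge} on $M$-independent vertices $a,b$ is an enumeration $w$ of $\bdd(ab)$ in which $a$ and $b$ are marked subtuples. A \emph{triangle} consists of three $M$-independent vertices and an edge on each pair.

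\noindent 4) $T$ has \emph{3-uniqueness over models} when, for every model $M$, the type of a triangle over $M$ is determined by the types of its three edges. It has \emph{4-amalgamation over models} when any four triangle types, arranged as the faces of a tetrahedron and agreeing on common edges, are realized together on four independent vertices.
\end{definition}

\begin{theorem}\label{0.2}
For simple $T$ the following are equivalent.
\begin{enumerate}
\item[(a)] $T$ is 2-dependent.
\item[(b)] For every model $N$, types $p(x_1),q(x_2)\in S(N)$ and formula $\varphi(x_1,x_2;y)$, the free amalgams of $p,q$ induce only finitely many $\varphi$-types over $N$.
\item[(c)] The number of free amalgams of two finitary types over a model is bounded by a cardinal depending only on $T$.
\item[(d)] Over a model, the type of an independent family of vertices is determined by the types of its pairs.
\item[(e)] $T$ has 3-uniqueness over models.
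\end{enumerate}
If they hold, the bound in (c) is $2^{|T|}$ and $T$ has 4-amalgamation over models. If they fail, then for every $\lambda\ge|T|$ some two finitary types over a model of size $\lambda$ have $2^\lambda$ free amalgams.
\end{theorem}

As in \cite{Sh886}, $G_A$ denotes the least subgroup of $G$ of bounded index which is type-definable over $A$.

\begin{theorem}\label{0.3}
Let $T$ be simple and 2-dependent.
\begin{enumerate}
\item If the group $G$ is type-definable over a model $M$, and $A,B\supseteq M$ are independent over $M$, then $G_{A\cup B}=G_A\cap G_B$.
\item Every Lascar strong type of SU-rank 1 is one-based or stationary (hence stable).
\item Every infinite interpretable field has a unique generic type. If $T$ is supersimple, the field is algebraically closed.
\item If $T$ is supersimple and $\aleph_0$-categorical, then $T$ has finite SU-rank and is one-based.
\end{enumerate}
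\end{theorem}

Our first step works in every arity. It gives a higher form of ``stable $=$ simple $+$ dependent'': a simple theory is $n$-dependent iff no formula has the functional order property $\mathrm{FOP}_n$ (Theorem \ref{1.4}). This property was introduced by Terry and Wolf and developed in \cite{ACT}.

The closest earlier work is by Chernikov \cite{Ch}; see also \cite[\S6]{Ha}. He connected $k$-dependence with $(k+1)$-uniqueness and finite multiplicity in simple theories \emph{assumed} to have higher amalgamation. In particular, given 4-amalgamation, he showed that 2-dependence, 3-uniqueness and $\mathrm{NFOP}_2$ are equivalent. Simple theories can fail 4-amalgamation even over models. Theorem \ref{0.2} removes that hypothesis and derives it from 2-dependence. Viewing a failure of 3-uniqueness as a groupoid, which underlies the proof of \ref{2.4}, goes back to Hrushovski \cite{Hr} and Goodrick and Kolesnikov \cite{GK}. For coheirs and amalgamation over models in stable theories see \cite{dPKM}.

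Part (1) of \ref{0.3} is an exact form, for simple theories, of the law in \cite[\S2]{Sh886}. Part (2) is a precise form of the suggestion of Chernikov and Hempel, whose result on generic predicates in \cite{CH2} points the same way. Part (3) proves their conjecture for supersimple fields and $n=2$. It was known for pseudofinite and PAC fields \cite{Be,He}, but supersimple fields are not known to be PAC.

Part (4) is due to Cherlin, Harrington and Lachlan \cite{CHL} when $T$ is superstable. Its conclusion is also known for smoothly approximable structures \cite{ChHr}, which are 2-dependent, and for simple theories with quantifier elimination in a finite relational language \cite{BFM}. That 2-dependence should account for the modularity in \cite{ChHr} is a remark of Hrushovski recorded in \cite[\S0]{Sh886}.

\begin{context}\label{0.4}
From now on $T$ is simple. Sets and tuples are small. Tuples substituted in formulas are real or imaginary; others may be infinite and hyperimaginary. We take $\bdd(X)$ to be the set of countable hyperimaginaries bounded over $X$, and \emph{closed} means boundedly closed. A model is identified with its closure. We write $c\equiv^L_Xc'$ for $c\equiv_{\bdd(X)}c'$. When $c\equiv_Xc'$, to \emph{transport} $d$ is to choose $d'$ with $cd\equiv_Xc'd'$.
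\end{context}

We use the basic theory of forking and canonical bases \cite{Wa}, and in particular the following.

\begin{fact}\label{0.5}
1) (The independence theorem, IT.) Let $D$ be closed and $B_1,\dots,B_k$ independent over $D$. If $c_1,\dots,c_k$ have the same type over $D$ and $c_i\ind_DB_i$, then there is $c\ind_DB_1\dots B_k$ with $c\equiv^L_{DB_i}c_i$ for all $i$.

\noindent 2) Hence, given finitely many types over a closed set $D$ and a free amalgam of each pair of them, some $D$-independent family realizes all these amalgams.

\noindent 3) For $p\in S(M)$, the condition ``$x\models p$ and $x\ind_Mz$'' on $(x,z)$ is type-definable over $M$.
\end{fact}

\section{Coding functions and counting amalgams}

The point of this section is \ref{1.3}: in a simple theory, a formula which codes $n$-place functions is already $n$-independent. Throughout, $n\ge2$. For disjoint sets $I_1,\dots,I_n$, a family $(a_i)$ indexed by their union, and $\eta\in\prod_\ell I_\ell$, let $a_\eta=(a_{\eta(1)},\dots,a_{\eta(n)})$.

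\begin{definition}\label{1.1}
1) Let $\Sigma$ be a non-empty set of partial types $r(x_1,\dots,x_n)$. A \emph{$\Sigma$-pattern} consists of disjoint linear orders $I_1,\dots,I_n$ and a map $g:\prod I_\ell\to\Sigma$. A \emph{realization} is a family $(a_i)$ with $a_\eta\models g(\eta)$ for all $\eta$. It is \emph{in} $\bar p=(p_1,\dots,p_n)$ when $a_i\models p_\ell$ for $i\in I_\ell$.

\noindent 2) $\psi(x_1,\dots,x_n;y)$ \emph{codes functions} when there are $c_v$ $(v<\omega)$ such that for all finite $I_\ell$ and all $g:\prod I_\ell\to\omega$ some family $(a_i)$ satisfies
\[ \psi(a_\eta;c_v)\iff g(\eta)=v. \]
It does so \emph{freely over} a model $M$ when moreover the $c_v$ lie in $M$ and, for some fixed $p_1,\dots,p_n\in S(M)$, the family can always be chosen $M$-independent and in $\bar p$.
\end{definition}

\begin{claim}\label{1.2}
Assume that the types in $\Sigma$ are over $C$ and that every finite $\Sigma$-pattern is realized. Then there are a model $N\supseteq C$ of size at most $|C|+|T|$ and $p_1,\dots,p_n\in S(N)$ such that every finite $\Sigma$-pattern has an $N$-independent realization in $\bar p$.
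\end{claim}

\begin{proof}
Call a tuple $\bar p$ of partial types over $B\supseteq C$ \emph{rich} when every finite pattern is realized in $\bar p$. Finite ordered $n$-partite hypergraphs with finitely many edge colours form a Ramsey class (\cite{NR}; see \cite{CPT} for this use). So by compactness:
\begin{enumerate}
\item[$\circledast$] if $\bar p$ is rich over $B$, then every pattern has a realization in $\bar p$ which is \emph{$B$-indiscernible}, i.e.\ the type over $B$ of a finite subfamily depends only on the isomorphism type of the induced pattern.
\end{enumerate}
As $n\ge2$, in such a realization all members of one part have the same type over $B$. Apply $\circledast$ to a pattern containing all finite ones. This shows that a rich tuple extends to a rich tuple of complete types over any larger set. By compactness, an increasing union of rich tuples is rich.

Hence there is a rich tuple $\bar p$ of complete types over a model $N$ of the required size such that, in every rich extension over $N$ and finitely many further parameters, no coordinate forks over $N$. Otherwise we could build a chain of length $|T|^+$ contradicting local character.

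Let $F=\{i_0,\dots,i_m\}$ be a finite pattern, listed increasingly within each part, and let $F_k=\{i_j:j<k\}$. For each $k\le m$ add, above $F$, a pattern $H_k$ containing all finite patterns. Arrange that any two points in the same part of $H_k$ are related to $F_k$ in the same way, and that those in the part of $i_k$ are related to $F_k$ as $i_k$ is. Define the remaining values of $g$ arbitrarily.

Take an $N$-indiscernible realization of this pattern in $\bar p$. The types of the members of $H_k$ over $N\cup\{a_i:i\in F_k\}$ form a rich extension of $\bar p$, and one of them is the type of $a_{i_k}$. So that type does not fork over $N$, and $(a_i)_{i\in F}$ is independent.
\end{proof}

\begin{mc}\label{1.3}
If $\psi(x_1,\dots,x_n;y)$ codes functions freely over a model $M$, then $\psi$ witnesses that $T$ is $n$-independent.
\end{mc}

\begin{proof}
We prove the following by induction on $s\le n$.
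\begin{enumerate}
\item[$(*)_s$] Let $I_1,\dots,I_n,V$ be non-empty sets, with $I_1,\dots,I_s$ finite, and let $g:\prod I_\ell\to V$. Then there is an $M$-independent family $\bar a=(a_i)$ such that for every $h:I_1\times\dots\times I_s\to V$ some $c_h\ind_M\bar a$ satisfies
\[ \psi(a_\eta;c_h)\iff g(\eta)=h(\eta(1),\dots,\eta(s)). \]
\end{enumerate}
This suffices: in $(*)_n$ take $V=\{0,1\}$ and $g$ constant, and use compactness.

\smallskip\noindent\underline{Stage A}: $(*)_0$ holds.

Here $h$ is just a member of $V$. Require the displayed equivalences, and require that each $a_i$ realize the appropriate $p_\ell$ and be independent over $M$ from all the other $a_j$ and all the $c_h$ together. By \ref{0.5}(3) this is a partial type. By hypothesis each finite part of it is realized, with the $c_h$ taken in $M$.

\smallskip\noindent\underline{Stage B}: For a finite set $P$, a set $V$ and a cardinal $\kappa$ there is a set $W$ with the following property. For every colouring of $W^P$ by $\kappa$ colours there are injections $e_\pi:V\to W$ $(\pi\in P)$ such that $\prod_\pi e_\pi[V]$ is monochromatic.

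Indeed, let $\lambda_1=(\kappa+|V|+\aleph_0)^+$ and $\lambda_{j+1}=(2^{\lambda_j})^+$, and take $W=\lambda_{|P|}$. Restrict the colouring to $\prod_{j\le|P|}\lambda_j$ and apply the pigeonhole principle to the coordinates from the last to the first.

\smallskip\noindent\underline{Stage C}: Assume $(*)_s$ with $s<n$, and let $I_\ell,V,g$ be given for $(*)_{s+1}$.

Put $P=\prod_{\ell\le s}I_\ell$ and $Q=\prod_{\ell>s+1}I_\ell$. Take $W$ from Stage B for $\kappa=2^{|T|+|M|+\sum|I_\ell|}$. Apply $(*)_s$ with $W$ in place of $V$, with $W^{P\times Q}\times I_{s+1}$ in place of $I_{s+1}$, and with the function
\[ g'(\pi,(f,i),\rho)=f(\pi,\rho). \]
We get a family $\bar a'$ and tuples $c'_k$ for $k\in W^P$. Let $B=M\cup\{a'_i:i\in I_\ell,\ \ell\ne s+1\}$. Colour $k$ by the Lascar strong type of $c'_k$ over $B$. There are at most $\kappa$ colours, so we get injections $e_\pi$ as in Stage B.

For $i\in I_{s+1}$ let $f_i(\pi,\rho)=e_\pi(g(\pi,i,\rho))$ and $a_i=a'_{(f_i,i)}$. In the other parts let $a_i=a'_i$. The family $\bar a$ is independent over $M$.

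\smallskip\noindent\underline{Stage D}: $\bar a$ is as required in $(*)_{s+1}$.

Let $h:P\times I_{s+1}\to V$. For $i\in I_{s+1}$ put $k_i(\pi)=e_\pi(h(\pi,i))$. As each $e_\pi$ is injective,
\[ \psi(a_{(\pi,i,\rho)};c'_{k_i})\iff g(\pi,i,\rho)=h(\pi,i). \]
The $c'_{k_i}$ have the same Lascar strong type over $B$. Also $c'_{k_i}\ind_Ba_i$, and the $a_i$ $(i\in I_{s+1})$ are independent over $B$. By IT there is $c_h\ind_B\bar a$ with $c_h\equiv_{Ba_i}c'_{k_i}$ for all $i\in I_{s+1}$. It satisfies the required equivalences. Since $c_h\ind_MB$, we also have $c_h\ind_M\bar a$.
\end{proof}

Recall from \cite{ACT} that $\varphi$ has $\mathrm{FOP}_n$ when there are $a_f$, for $f:\omega^{n-1}\to\omega$, and $b^\ell_i$ such that $\varphi(a_f,b^1_{i_1},\dots,b^n_{i_n})$ holds iff $i_n\le f(i_1,\dots,i_{n-1})$.

\begin{theorem}\label{1.4}
For simple $T$ and $n\ge2$ the following are equivalent: $T$ is $n$-independent; some formula has $\mathrm{FOP}_n$; some $\psi(x_1,\dots,x_n;y)$ codes functions.
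\end{theorem}

\begin{proof}
The first clearly implies the second. If $\varphi$ has $\mathrm{FOP}_n$, then $\varphi(\bar x,y)\wedge\neg\varphi(\bar x,y')$ codes functions, with $c_v=(b^n_v,b^n_{v+1})$. A formula which codes functions does so freely over some model by \ref{1.2}, and then \ref{1.3} applies.
\end{proof}

\begin{theorem}\label{1.5}
1) If $T$ is 2-dependent, then \ref{0.2}(b) holds. Hence two types of real tuples of length at most $\mu$ over a model have at most $2^{|T|+\mu}$ free amalgams.

\noindent 2) If $T$ is 2-independent and $\lambda\ge|T|$, then some two finitary types over a model of size $\lambda$ have $2^\lambda$ free amalgams.
\end{theorem}

\begin{proof}
1) Suppose the free amalgams of $p,q\in S(N)$ induce infinitely many $\varphi$-types. Pick $d_0\in N$ which splits this set of $\varphi$-types. Keep an infinite side, pick an amalgam $r_0$ on the other side, and repeat inside the side kept.

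Pass to a subsequence, and replace $\varphi$ by $\neg\varphi$ if necessary. We get $\varphi(\bar x;d_i)\in r_i$ and $\neg\varphi(\bar x;d_i)\in r_j$ for $j>i$. By Ramsey's theorem we may assume that the truth value of ``$\varphi(\bar x;d_i)\in r_j$'' is constant for $j<i$. If it is false, $\varphi(\bar x;d_i)$ belongs to $r_j$ only for $j=i$. If it is true, $\varphi(\bar x;d_{i+1})\wedge\neg\varphi(\bar x;d_i)$ belongs to $r_j$ only for $j=i+1$.

In both cases we have a formula $\psi$, tuples $c_v\in N$ and free amalgams $q_v$ such that $\psi(\bar x;c_v)\in q_{v'}$ iff $v=v'$. For finite $g:I_1\times I_2\to\omega$, Fact \ref{0.5}(2) gives an $N$-independent family with $a_\eta\models q_{g(\eta)}$. So $\psi$ codes functions freely over $N$, contradicting \ref{1.3}.

2) Let the formulas $\varphi(x_1,b_j;c_\xi)$, for $j<\omega$ and $\xi<\lambda$, be independent. For $X\subseteq\lambda$ let $r_X(x_1,x_2)$ say that $\varphi(x_1,x_2;c_\xi)$ holds exactly for $\xi\in X$. Every finite $\{r_X:X\subseteq\lambda\}$-pattern is realized. Take $N,p_1,p_2$ from \ref{1.2}. Each $r_X$ extends to a free amalgam of $p_1,p_2$.
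\end{proof}

\section{From boundedly many amalgams to one}

Here we finish the proof of Theorem \ref{0.2}. The main step is \ref{2.4}, which will be used twice. If there are boundedly many solutions, they stop splitting over a large enough base. Comparing several copies of that base gives a cocycle, and over a model this cocycle must be trivial.

\begin{hypothesis}\label{2.1}
$M$ is a model, and $e$ is the type over $M$ of an edge $w$, with vertices $a(w),b(w)$.
\end{hypothesis}

\begin{definition}\label{2.2}
1) A \emph{problem} is a triple $(D,\alpha,\beta)$ such that:
\begin{enumerate}
\item[(a)] $D\supseteq M$ is closed;
\item[(b)] $\alpha=\tp(u/D)$, where $u$ has a marked subtuple $a(u)\equiv_Ma(w)$ with $a(u)\ind_MD$ and $u\subseteq\bdd(a(u)D)$;
\item[(c)] $\beta=\tp(v/D)$, with the same conditions for a marked subtuple $b(v)\equiv_Mb(w)$.
\end{enumerate}
It is \emph{thin} when every entry of $u$ is an entry of $a(u)$, and every entry of $v$ is an entry of $b(v)$.

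\noindent 2) $\Sol(D,\alpha,\beta)$ is the set of types $\tp(wuv/D)$ with
\[ w\models e,\quad u\models\alpha,\quad v\models\beta,\quad a(w)=a(u),\quad b(w)=b(v),\quad w\ind_MD. \]

\noindent 3) $(D',\alpha',\beta')$ \emph{extends} $(D,\alpha,\beta)$ when $D\subseteq D'$, $\alpha\subseteq\alpha'$ and $\beta\subseteq\beta'$. The larger types may have more variables, but the marked ones are the same.
\end{definition}

\begin{observation}\label{2.3}
If $(D',\alpha',\beta')$ extends $(D,\alpha,\beta)$, then the restriction map $\Sol(D',\alpha',\beta')\to\Sol(D,\alpha,\beta)$ is onto.
\end{observation}

\begin{proof}
Let $wuv$ realize a solution over $D$, so $u\ind_Dv$. The type $\alpha'$ prescribes a non-forking extension of $\tp(D'/D)$ to $Du$, and $\beta'$ prescribes one to $Dv$. By IT one copy of $D'$ realizes both and is independent from $uv$, hence from $w$, over $D$. Move this copy to $D'$ by an automorphism over $D$, and transport the additional coordinates of $\alpha'$ and $\beta'$.
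\end{proof}

\begin{mc}\label{2.4}
Let $\cK$ be the class of all thin problems, or the class of all problems. If for some $\kappa$ every problem in $\cK$ has at most $\kappa$ solutions, then every problem in $\cK$ has at most one solution.
\end{mc}

\begin{proof}
\underline{Stage A}: Call a problem in $\cK$ \emph{final} when restriction from each of its extensions in $\cK$ is bijective. Every problem in $\cK$ has a final extension whose base is a model.

[Why? If it has no final extension, build an increasing chain in $\cK$ of length $\kappa^+$ in which no successor step is bijective. The chain has an upper bound in $\cK$. By \ref{2.3} the restriction maps induce a strictly decreasing $\kappa^+$-sequence of equivalence relations on the solutions of that bound. This is impossible on a set of size at most $\kappa$. Lastly, an extension in $\cK$ of a final problem is final, so the base can be enlarged to a model.]

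By \ref{2.3} it is enough to treat such a final problem. Let $y^0$ enumerate its base, let $u^0,v^0$ realize its two types, and let $\Sigma$ be its set of solutions.

\smallskip\noindent\underline{Stage B}: We define the cocycle.

The letters $y,y_i,y_*$ will denote realizations of $\tp(y^0/M)$. A \emph{left system} over $\bar y=(y_1,\dots,y_k)$ is a tuple $\bar u=(u_1,\dots,u_k)$ such that $u_iy_i\equiv_Mu^0y^0$, all the $a(u_i)$ equal one vertex $a$, and $a\ind_M\bar y$. \emph{Right systems} $\bar v$ are defined in the same way from $v^0$.

A left and a right system give a problem $(D,\tp(\bar u/D),\tp(\bar v/D))$ in $\cK$, where $D=\bdd(\bar y)$. For each $i$ it extends the copy of our final problem over $y_i$. So restriction gives bijections $\rho_i$ from its set of solutions onto $\Sigma$. Let
\[ F_{ij}(\bar u,\bar v)=\rho_j\circ\rho_i^{-1}\in\mathrm{Sym}(\Sigma). \]
This construction is invariant under $\mathrm{Aut}(\gC/M)$, and:
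\begin{enumerate}
\item[$\circledast_1$] $F_{ik}=F_{jk}\circ F_{ij}$;
\item[$\circledast_2$] $F_{ij}$ depends only on $y_iy_j$ and on the Lascar strong types of $u_iu_j$ and of $v_iv_j$ over $y_iy_j$.
\end{enumerate}
For $\circledast_2$, note that $\rho_i$ and $\rho_j$ factor through the solutions of the corresponding problem over $\bdd(y_iy_j)$.

\smallskip\noindent\underline{Stage C}: Let $y_1\ind_My_2$, let $\bar v$ be a right system over $\bar y=(y_1,y_2)$, and let $s_1,s_2\in\Sigma$. Then $F_{12}(\bar u,\bar v)(s_1)=s_2$ for some left system $\bar u$.

[Why? Let $b=b(v_1)=b(v_2)$. Choose $w_i,u'_i$ such that $w_iu'_iv_i$ realizes $s_i$ over $y_i$. Then $w_1\equiv_bw_2$, $w_i\ind_by_iv_i$ and $y_1v_1\ind_by_2v_2$. By IT over $b$ there is $w\ind_b\bar y\bar v$ with $w\equiv_{y_iv_i}w_i$ for $i=1,2$. As $b\ind_M\bar y$, we get $w\ind_M\bar y$. Transport $u'_i$ to $u_i$. Then $\bar u$ is a left system, and $w\bar u\bar v$ realizes a solution which restricts to $s_1$ and to $s_2$.]

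It remains to find one right system for which $F_{12}$ is always the identity.

\smallskip\noindent\underline{Stage D}: We choose right systems uniformly. This is where $M$ and $y^0$ must be models.

Let $y'\equiv_My^0$ with $\tp(y'/y^0)$ finitely satisfiable in $M$. By IT over $M$ there is a right system over $(y',y^0)$. Let $z$ be a real tuple representing it. Every finite part $t$ of $\tp(y'z/y^0)$ is satisfied by a tuple $m_t$ from $M$ together with a tuple $z_t$ from $y^0$. To see this, first quantify out $z$ to find $m_t$, and then use that $y^0$ is a model.

Let $\cU$ be an ultrafilter on the set of such $t$ containing all the sets $\{t:t\supseteq t_0\}$. For any $y$, let $z_t(y)$ be the tuple from $y$ which corresponds to $z_t$.

Fix a model $N\supseteq M$ which is $\mu^+$-saturated and strongly $\mu^+$-homogeneous, where $\mu\ge|T|$ bounds the lengths of $y^0$ and of real representatives of $u^0,v^0$. A hyperimaginary tuple is \emph{in $N$} when it has a representative there. Embed the ultrapower $N^{\cU}$ elementarily in $\gC$ over $N$. Let $y_*=(m_t)_t/\cU$ and, for $y$ in $N$, let $z(y)=(z_t(y))_t/\cU$. By \L o\'s's theorem:
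\begin{enumerate}
\item[$\circledast_3$] $y_*\equiv_My^0$, and $\tp(y_*/N)$ is finitely satisfiable in $M$, so $y_*\ind_MN$;
\item[$\circledast_4$] $z(y)$ represents a right system $(v_*(y),v(y))$ over $(y_*,y)$.
\end{enumerate}
Taking ultrapowers of automorphisms, we also get:
\begin{enumerate}
\item[$\circledast_5$] every $f\in\mathrm{Aut}(N/M)$ extends to an automorphism of $\gC$ which fixes $y_*$ and maps each $z(y)$ to $z(f(y))$.
\end{enumerate}

Let $\bar y$ be $M$-independent and in $N$. Call a right system $\bar v$ over $\bar y$ \emph{standard} when it extends to a right system $(v_*,\bar v)$ over $(y_*,\bar y)$ such that
\[ v_*v_i\equiv^L_{y_*y_i}v_*(y_i)v(y_i)\quad\text{for all }i. \]
Subsystems of standard systems are standard. Moreover, standard systems exist.

[Why? The $y_i$ are independent over $y_*$ by $\circledast_3$. The $v_*(y_i)$ have the same type over $y_*$, and $v_*(y_i)\ind_{y_*}y_i$. So IT over $y_*$ gives $v_*$, and we transport each $v(y_i)$ to $v_i$.]

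\smallskip\noindent\underline{Stage E}: Let $y_1,y_2$ be $M$-independent and in $N$, and let $\bar u$ be a left system over them. Then $F_{12}(\bar u,\bar v)$ is the same for all standard $\bar v$. Call it $H(y_1u_1,y_2u_2)$.

[Why? We have $y_*\ind_My_1y_2$. Apply IT over $M$ to the vertex $a(u_1)$, and transport. This gives a left system $(u_*,\bar u')$ over $(y_*,y_1,y_2)$ with $\bar u'\equiv^L_{y_1y_2}\bar u$. By $\circledast_1$ and $\circledast_2$,
\[ F_{12}(\bar u,\bar v)=F_{12}(\bar u',\bar v)=F_{*2}\circ F_{*1}^{-1}, \]
where the last two maps are computed from $(u_*,\bar u')$ and $(v_*,\bar v)$. By $\circledast_2$ and the definition of ``standard'', neither depends on $\bar v$.]

\smallskip\noindent\underline{Stage F}: If $\bar u$ is also in $N$, then $H(y_1u_1,y_2u_2)$ is the identity.

[Why? By $\circledast_5$ and the choice of $N$, for arguments in $N$ the value of $H$ depends only on their type over $M$. Let $a=a(u_1)=a(u_2)$. The tuples $y_1u_1$ and $y_2u_2$ have the same type over the closed set $a$, and they are independent over it. By IT over $a$ there is a third realization $y_3u_3$ of this type, independent from the first two over $a$, with
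\[ y_1u_1y_3u_3\equiv_ay_2u_2y_3u_3. \]
By saturation we may take it in $N$. Then $y_1,y_2,y_3$ are $M$-independent, and $(u_1,u_2,u_3)$ is a left system over them. Write $H_{ij}=H(y_iu_i,y_ju_j)$. Applying $\circledast_1$ with a standard right system gives $H_{13}=H_{23}\circ H_{12}$. The displayed equality of types gives $H_{13}=H_{23}$.]

\smallskip\noindent\underline{Stage G}: Fix $M$-independent $y_1,y_2$ in $N$ and a standard $\bar v$ over them. Given $s_1,s_2\in\Sigma$, take $\bar u$ as in Stage C. By $\circledast_2$ and saturation we may assume that $\bar u$ is in $N$. Stage F now gives $s_1=s_2$.
\end{proof}

\begin{claim}\label{2.5}
Let $T$ be 2-dependent.

\noindent 1) Every thin problem has at most one solution.

\noindent 2) Let $a_1,\dots,a_k$ be independent vertices over $M$. Let $c,c'$ be vertices, each independent from $a_1\dots a_k$ over $M$. If $c\equiv_{a_i}c'$ for all $i$, then $c\equiv^L_{a_1\dots a_k}c'$.

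\noindent 3) Clause (d) of \ref{0.2} holds.
\end{claim}

\begin{proof}
1) We check the hypothesis of \ref{2.4}. By \ref{2.3} we may assume that $D$ is a model. Fix the types over $D$ of real representatives of $a(u)$ and of $b(v)$; their lengths depend only on $e$. By the extension property, each free amalgam of $\alpha,\beta$ lifts to a free amalgam of these real types. So \ref{1.5}(1) bounds the number of possibilities for $\tp(a(w)b(w)/D)$. The number of conjugates of $w$ over $a(w)b(w)$ is also bounded in terms of $e$.

2) For $k=2$ this is (1), with $D$ the range of $c$ and $e$ the type of an edge on $a_1,a_2$: move $c'$ to $c$ by an automorphism over $M$. For larger $k$ use induction, applying the case $k=2$ to $\bdd(a_1\dots a_{k-1})$ and $a_k$.

3) Use (2) and induction on the size of a finite subfamily.
\end{proof}

\begin{claim}\label{2.6}
If $T$ is 2-dependent, then every problem has at most one solution.
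\end{claim}

\begin{proof}
Again we need only a bound. By \ref{2.3}, and after deleting repeated coordinates, we may assume that $u$ and $v$ enumerate $\bdd(a(u)D)$ and $\bdd(b(v)D)$ without repetitions. As $w$ has boundedly many conjugates over $a(w)b(w)$, it suffices to show that all solutions have the same restriction $\tp(uv/D)$.

Let $q,q'$ be two such restrictions. Both are free amalgams of $\alpha,\beta$. By \ref{0.5}(2) there are $D$-independent families $(u_0,u_1,v_0,v_1)$ and $(u'_0,u'_1,v'_0,v'_1)$ such that:
\begin{enumerate}
\item[(a)] $u_0u_1\equiv_Du'_0u'_1$ and $v_0v_1\equiv_Dv'_0v'_1$;
\item[(b)] every $u_iv_j$ realizes $q$;
\item[(c)] $u'_iv'_j$ realizes $q$ for $(i,j)\ne(0,0)$, and $u'_0v'_0$ realizes $q'$.
\end{enumerate}
The vertices $D,a(u_0),a(u_1),b(v_0),b(v_1)$ are independent over $M$. Their pairs have the same types over $M$ as in the primed family, because $q$ and $q'$ both come from $e$. So by \ref{2.5}(3) we may assume that $a(u'_i)=a(u_i)$ and $b(v'_j)=b(v_j)$.

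Then $u'_i=u_i\circ\pi_i$ and $v'_j=v_j\circ\rho_j$ for some permutations $\pi_i,\rho_j$ of the index sets. The pairs $(\pi,\rho)$ of permutations of the variables which preserve $q$ form a group. By (b) and (c) it contains $(\pi_i,\rho_j)$ for $(i,j)\ne(0,0)$. So it contains
\[ (\pi_0,\rho_1)(\pi_1,\rho_1)^{-1}(\pi_1,\rho_0)=(\pi_0,\rho_0), \]
and therefore $q'=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{0.2}]
Theorem \ref{1.5} gives (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(a) and the two counts. Claim \ref{2.5} gives (a)$\Rightarrow$(d). Claim \ref{2.6} gives (a)$\Rightarrow$(e): take $D$ to be one vertex of the triangle, and $u,v$ the two edges through it.

Each of (d) and (e) implies that the type of three independent vertices is determined by the types of the pairs. We deduce (c) from this. Let $p,q\in S(N)$ be finitary, and choose $M\prec N$ of size at most $|T|$ over which they do not fork. Fix the types over $N$ of enumerations of $\bdd(Ma)$ and $\bdd(Mb)$, for $a\models p$ and $b\models q$. Each free amalgam of $p,q$ extends to a free amalgam of these two types, and the latter is determined by its restriction to $M$. The number of such restrictions is bounded in terms of $T$.

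Finally, assume (e) and take four compatible triangle types. By \ref{0.5}(2) there are four independent vertices whose pairs have the prescribed types. Choose on each pair an edge of the prescribed type. By (e), the four triangles have the prescribed types.
\end{proof}

\section{Groups, minimal types and fields}

We now prove Theorem \ref{0.3}.

\begin{hypothesis}\label{3.1}
$T$ is simple and 2-dependent.
\end{hypothesis}

\begin{fact}[\cite{Pi}, {\cite[Ch.~4]{Wa}}]\label{3.2}
Let the group $G$ be type-definable over $X$.
\begin{enumerate}
\item[(a)] Generic types exist and do not fork over $X$. They are preserved by non-forking extension, translation and definable automorphisms. If $g_1,g_2$ are independent generics, then $g_1,g_2,g_1g_2$ are pairwise independent generics.
\item[(b)] $G_X=G_{\bdd(X)}$ is normal, and the coset $gG_X$ depends only on the Lascar strong type of $g$ over $X$.
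\item[(c)] If $g\in G_X$ is generic over $X$, there is a generic $h\ind_Xg$ with $h\equiv^L_Xhg$.
\item[(d)] A subgroup of bounded index which is type-definable over $X$ is generated by its elements that are generic over $X$.
\end{enumerate}
\end{fact}

\begin{theorem}\label{3.3}
If $G$ is type-definable over a model $M$, and $A,B\supseteq M$ are independent over $M$, then $G_{A\cup B}=G_A\cap G_B$.
\end{theorem}

\begin{proof}
We may assume that $A,B$ are closed. For $g$ generic over $M$, let $\bar g$ enumerate $\bdd(Mg)$, starting with $g$. Let $s,t$ be non-forking extensions of $\tp(\bar g/M)$ to $A$ and to $B$. By IT some $\bar g'\ind_MAB$ realizes $s\cup t$. By \ref{2.5}(2) the coset $\theta(s,t)=g'G_{A\cup B}$ depends only on $s,t$.

Fix a global coheir of $\tp(A/M)$. For any type over $M$, requiring $A$ to realize this coheir over a realization singles out a non-forking extension to $A$. For $\tp(\bar g/M)$ call it $s^*$. Define $t^*$ from $B$ in the same way.

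Let $g_1,g_2$ be independent generics over $M$, and let $g_3=g_1g_2$. Take any non-forking extension of $\tp(\bar g_1\bar g_2\bar g_3/M)$ to $A$, with restrictions $s_1,s_2,s_3$. Take any such extension to $B$, with restrictions $t_1,t_2,t_3$. By IT they have a common realization independent from $AB$, so
\begin{enumerate}
\item[$\circledast_1$] $\theta(s_1,t_1)\theta(s_2,t_2)=\theta(s_3,t_3)$.
\end{enumerate}
By IT any two of the $s_i$ can be prescribed. The triple $(s_1^*,s_2^*,s_3^*)$ also occurs. The same holds for the $t_i$.

Given $t,t'$, use triples $(t,t_2,t_3)$ and $(t',t'_2,t_3)$. Keep $s_2$ fixed and let $s_1=s$ vary. By $\circledast_1$,
\[ \theta(s,t')^{-1}\theta(s,t)=\theta(s_2,t'_2)\theta(s_2,t_2)^{-1}, \]
which does not depend on $s$. Hence
\begin{enumerate}
\item[$\circledast_2$] $\theta(s,t)=\theta(s,t^*)\,\theta(s^*,t^*)^{-1}\,\theta(s^*,t)$.
\end{enumerate}

For $g$ generic over $A$ put $f(g)=\theta(\tp(\bar g/A),t^*)$. This does not depend on the enumeration $\bar g$, so it depends only on $\tp(g/A)$. By $\circledast_1$, $f(hg)=f(h)f(g)$ for $A$-independent generics $h,g$. By \ref{3.2}(c), $f(g)=1$ when $g\in G_A$. The same argument over $B$ and over $M$ shows that $\theta(s^*,\tp(\bar g/B))=1$ for generic $g\in G_B$, and that $\theta(s^*,t^*)=1$ for generic $g\in G_M$.

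So by $\circledast_2$ every $g\in G_A\cap G_B$ which is generic over $AB$ lies in $G_{A\cup B}$. Now use \ref{3.2}(d). The other inclusion is trivial.
\end{proof}

The next claim says that a non-linear family of algebraic functions can take values only in a stationary type.

\begin{claim}\label{3.4}
Let $b$ be a vertex over a model $M$. Assume:
\begin{enumerate}
\item[(a)] $a_1,a_2,b$ are independent over $M$;
\item[(b)] $a_1x_1\equiv_ba_2x_2$ and $x_1\in\bdd(a_1b)$;
\item[(c)] $x_2\ind_Ma_1a_2x_1$.
\end{enumerate}
Then $\tp(x_1/M)$ is stationary.
\end{claim}

\begin{proof}
Let $\bar a_1$ enumerate $\bdd(Ma_1)$, and let $w_1$ be an edge on $\bar a_1,b$. Let $\bar a_2,w_2$ be their images under an automorphism over $b$ sending $a_1x_1$ to $a_2x_2$.

Suppose $\tp(x_1/M)$ has two non-forking extensions to a closed set $D\supseteq M$. By IT we can move $D$ over $M$ so that $\bar a_1\equiv_D\bar a_2$ and $D\ind_M\bar a_1\bar a_2x_1$. One of the two extensions differs from $\tp(x_1/D)$. By (c) and IT we can move $D$ again, over $\bar a_1\bar a_2x_1$, so that $x_2$ realizes that extension and $D\ind_Mw_1w_2$.

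Now $w_1$ and $w_2$ give solutions of the same thin problem over $D$. By \ref{2.5}(1), $w_1\equiv_Dw_2$. Hence $x_1\equiv_Dx_2$, a contradiction.
\end{proof}

Recall that $p\in S(A)$ is \emph{one-based} when $\Cb(c/B)\subseteq\bdd(Ac)$ for every finite tuple $c$ of realizations of $p$ and every closed $B\supseteq A$.

\begin{theorem}\label{3.5}
If $A$ is closed and $p\in S(A)$ has SU-rank 1, then $p$ is one-based or stationary.
\end{theorem}

\begin{proof}
Let $c,B$ witness that $p$ is not one-based. Take a model $M\supseteq A$ with $M\ind_AcB$, and let $b$ enumerate $\bdd(MB)$. Then $\Cb(c/b)=\Cb(c/B)$. This is not contained in $\bdd(Mc)$, because $B\ind_{Ac}M$.

Let $c_1=c$, and choose $c_2\equiv_bc_1$ with $c_2\ind_bc_1$. Then $c_2$ forks with $b$ over $Mc_1$, since otherwise $\Cb(c/b)\subseteq\bdd(Mc_1)$. Let $a_1\subseteq c_1$ be a basis of $c_1$ over $b$ in the pregeometry on $p$, and let $a_2\subseteq c_2$ correspond to it. Then $c_i\subseteq\bdd(a_ib)$, $a_1\ind_Mb$ and $a_2\ind_Mc_1b$.

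If $c_2\subseteq\bdd(Mc_1a_2)$, we would get $c_2\ind_{Mc_1}b$. So some coordinate $x_2$ of $c_2$ is outside $\bdd(Mc_1a_2)$. As $p$ has rank 1, this means $x_2\ind_AMc_1a_2$. Let $x_1$ be the corresponding coordinate of $c_1$. By \ref{3.4}, the non-forking extension $p'=\tp(x_2/M)$ of $p$ is stationary.

Suppose $p$ had two non-forking extensions to some $D\supseteq A$. We may assume $D\ind_AM$. By IT each of them would have a common non-forking extension with $p'$, which is impossible.
\end{proof}

\begin{theorem}\label{3.6}
An infinite interpretable field $K$ has a unique generic type. If $T$ is supersimple, then $K$ is algebraically closed.
\end{theorem}

\begin{proof}
Let $K$ be defined over a model $M$, and let $p\in S(M)$ be generic for $(K,+)$. Take independent realizations $a_1,b_1,x_1$ of $p$, and put $b_0=x_1-b_1a_1$. Then $a_1,b_0,b_1$ are independent. Let $b$ enumerate $\bdd(Mb_0b_1)$. Choose $a_2\equiv_ba_1$ with $a_2\ind_ba_1$, and put
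\[ x_2=b_0+b_1a_2=x_1+(a_2-a_1)b_1. \]
Since $b_1$ is generic over $Ma_1a_2x_1$, so is $x_2$. By \ref{3.4}, $p$ is stationary.

So there are boundedly many global generic types. The kernel of the action of $(K,+)$ on them therefore has bounded index. It is an ideal, because multiplication by non-zero elements permutes the generic types. So the kernel is $K$. If $a,a'$ are independent realizations of generic types $p,p'\in S(M)$, it follows that $a+a'$ realizes both. Thus $p=p'$.

Now let $T$ be supersimple. The homomorphisms $x\mapsto x^m$, and $x\mapsto x^\ell-x$ in characteristic $\ell>0$, have finite kernels. So their images have full SU-rank, and every coset of such an image contains a generic type. By uniqueness the maps are onto. The same applies to every finite extension of $K$. Hence $K$ is perfect, and no finite extension of $K$ has a proper Kummer or Artin--Schreier extension. By Macintyre's argument \cite{Ma}, $K$ is algebraically closed.
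\end{proof}

\begin{theorem}\label{3.7}
If $T$ is supersimple and $\aleph_0$-categorical, then $T$ has finite SU-rank and is one-based.
\end{theorem}

\begin{proof}
We work in $T^{\rm eq}$; hyperimaginaries are eliminated by \cite{BPW}. As in \cite{CHL}, we first treat the types of finite rank and then exclude rank $\omega$.

\smallskip\noindent\underline{Stage A}: Every type of finite rank is one-based.

Such a type is analysable in types of rank 1, and a type analysable in one-based types is one-based \cite{Wa2}. So consider a strong type $p$ of rank 1. By supersimplicity we may assume that it is over a finite set. By $\aleph_0$-categoricity its set of realizations $X$ is then definable.

If $p$ is not one-based, it is stationary by \ref{3.5}, so $X$ is strongly minimal. By the theorem of Zilber and Cherlin (see \cite{CHL}), an $\aleph_0$-categorical strongly minimal structure is locally modular, hence one-based. Canonical bases lie in the closure of Morley sequences, so one-basedness of $p$ can be tested in the structure induced on $X$. This is a contradiction.

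\smallskip\noindent\underline{Stage B}: Suppose some type has infinite rank. Then, after naming a finite set, there are imaginaries $x,y,b$ and $m<\omega$ such that:
\begin{enumerate}
\item[(a)] $\SU(x)=\omega$ and $x\ind y$;
\item[(b)] $x\equiv^L_by$, $x\ind_by$, $\SU(x/b)=m$ and $b\in\Cb(x/b)$;
\item[(c)] $\SU(b/xy)<\omega$.
\end{enumerate}

[Why? Some type $p$ over a finite set has rank exactly $\omega$; name that set. Only finitely many values $\SU(a'/a)$ occur for $a,a'\models p$. Let $m\ge1$ exceed the finite ones. Take a strong type $q\supseteq p$ of rank $m$ and a Morley sequence $(a_i)$ in $q$. By supersimplicity there is a finite $b\in\Cb(q)$ over which $q$ does not fork, and $b$ is algebraic over finitely many of the $a_i$.

So there is a least $k$ with $\SU(a_k/a_{<k})<\omega$. As $\SU(a_1/a_0)\ge m$, the choice of $m$ gives $k\ge2$. Name $a_{<k-2}$, and let $x=a_{k-2}$, $y=a_{k-1}$. Each later $a_j$ has finite rank over $xy$, which gives (c).]

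\smallskip\noindent\underline{Stage C}: Choose $d\equiv_yb$ with $d\ind_yxb$. Then $b\in\acl(xd)$.

[Why? We have $x\ind yd$ and $x\ind_bd$. Also $\SU(y/d)=m$, so (c) and the Lascar inequalities give $\SU(b/xd)<\omega$.

The type $\tp(x/d)$ has rank $\omega$. On its realizations, forking over $d$ is an equivalence relation, again by the Lascar inequalities. By $\aleph_0$-categoricity this relation is definable over $d$. Let $e\in\dcl(xd)$ be the class of $x$. An independent copy of $x$ over $ed$ has finite rank over $xd$, so $\SU(x/ed)<\omega$. Every $x'\equiv_{bd}x$ has finite rank over $b$, hence over $xd$. So $e\in\dcl(bd)$.

By Stage A applied to $\tp(x/ed)$, we get $b\in\Cb(x/bd)\subseteq\acl(xed)=\acl(xd)$.]

\smallskip\noindent\underline{Stage D}: Since $y\ind_dx$, Stage C gives $y\ind_db$. So $\SU(y/bd)=m=\SU(y/b)$, whence also $y\ind_bd$. Therefore $b\in\Cb(y/bd)\subseteq\acl(d)$. As $d\ind_yb$, we get $b\in\acl(y)$. Then $x\ind b$ by (a), so $\SU(x/b)=\omega$, contradicting (b).

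Hence all types have finite rank, and by Stage A they are one-based.
\end{proof}

\begin{discussion}\label{3.8}
1) The base in \ref{0.2}(d) has to be a model. Take the reduct of the random graph to the relation ``$\{x,y,z\}$ spans an odd number of edges''. It is simple and 2-dependent, but over $\emptyset$ the types of the pairs do not determine the type of a triple.

\noindent 2) Simplicity is needed in \ref{1.4}. An infinite-dimensional non-degenerate alternating form over a real closed field is 2-dependent and has $\mathrm{FOP}_2$ \cite{CH2,ACT}.

\noindent 3) The hypothesis of 2-dependence is needed in \ref{3.5}--\ref{3.7}. Pseudofinite fields show this for \ref{3.5} and \ref{3.6}. For \ref{3.7} take Hrushovski's $\aleph_0$-categorical structure of SU-rank 1 which is not one-based (see \cite{Wa}). By \ref{3.7}, every such structure is 2-independent.

\noindent 4) For $n\ge3$ we have proved only \ref{1.4}. Do \ref{3.5}--\ref{3.7} hold for simple $n$-dependent theories? The obstacle is \ref{2.3}. For two vertices it is the independence theorem, but for three vertices it is already a form of 4-amalgamation.
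\end{discussion}

\begin{thebibliography}{dPKM}

\bibitem[ACT]{ACT} A. Abd Aldaim, G. Conant and C. Terry, \emph{Higher arity stability and the functional order property}, Selecta Math. 31 (2025), article 59.

\bibitem[BFM]{BFM} J. Baldwin, J. Freitag and S. Mutchnik, \emph{Simple homogeneous structures and indiscernible sequence invariants}, arXiv:2405.08211.

\bibitem[Be]{Be} \"O. Beyarslan, \emph{Random hypergraphs in pseudofinite fields}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[BPW]{BPW} S. Buechler, A. Pillay and F. Wagner, \emph{Supersimple theories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[CHL]{CHL} G. Cherlin, L. Harrington and A. Lachlan, \emph{$\aleph_0$-categorical, $\aleph_0$-stable structures}, Ann. Pure Appl. Logic 28 (1985).

\bibitem[ChHr]{ChHr} G. Cherlin and E. Hrushovski, \emph{Finite Structures with Few Types}, Princeton Univ. Press, 2003.

\bibitem[Ch]{Ch} A. Chernikov, \emph{Towards higher classification theory}, in: Model Theory: Combinatorics, Groups, Valued Fields and Neostability, Oberwolfach Reports (2023).

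\bibitem[CH2]{CH2} A. Chernikov and N. Hempel, \emph{On $n$-dependent groups and fields II}, Forum Math. Sigma 9 (2021).

\bibitem[CH3]{CH3} A. Chernikov and N. Hempel, \emph{On $n$-dependent groups and fields III}, arXiv:2412.19921.

\bibitem[CPT]{CPT} A. Chernikov, D. Palac\'in and K. Takeuchi, \emph{On $n$-dependence}, Notre Dame J. Formal Logic 60 (2019).

\bibitem[dPKM]{dPKM} T. de Piro, B. Kim and J. Millar, \emph{Constructing the hyperdefinable group from the group configuration}, J. Math. Logic 6 (2006).

\bibitem[GK]{GK} J. Goodrick and A. Kolesnikov, \emph{Groupoids, covers, and 3-uniqueness in stable theories}, J. Symbolic Logic 75 (2010).

\bibitem[Ha]{Ha} J. Hanson, \emph{Indiscernible extraction at small large cardinals from a higher-arity stability notion}, arXiv:2506.19147.

\bibitem[He]{He} N. Hempel, \emph{On $n$-dependent groups and fields}, Math. Logic Quart. 62 (2016).

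\bibitem[Hr]{Hr} E. Hrushovski, \emph{Groupoids, imaginaries and internal covers}, Turkish J. Math. 36 (2012).

\bibitem[Ma]{Ma} A. Macintyre, \emph{On $\omega_1$-categorical theories of fields}, Fund. Math. 71 (1971).

\bibitem[NR]{NR} J. Ne\v set\v ril and V. R\"odl, \emph{Partitions of finite relational and set systems}, J. Combin. Theory Ser. A 22 (1977).

\bibitem[Pi]{Pi} A. Pillay, \emph{Definability and definable groups in simple theories}, J. Symbolic Logic 63 (1998).

\bibitem[Sh863]{Sh863} S. Shelah, \emph{Strongly dependent theories}, Israel J. Math. 204 (2014).

\bibitem[Sh886]{Sh886} S. Shelah, \emph{Definable groups for dependent and 2-dependent theories}, Sarajevo J. Math. 13 (2017).

\bibitem[Wa]{Wa} F. Wagner, \emph{Simple Theories}, Kluwer, 2000.

\bibitem[Wa2]{Wa2} F. Wagner, \emph{Some remarks on one-basedness}, J. Symbolic Logic 69 (2004).

\end{thebibliography}

\end{document}
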